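\documentclass[10pt, a4paper, reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\newcommand\TT{\mathbb{T}}
\newcommand\OO{\mathcal{O}}
\newcommand\DD{\mathcal{D}}
\newcommand\EE{\mathcal{E}}
\newcommand\ppp{\mathfrak{p}}
\newcommand\aaa{\mathfrak{a}}
\newcommand\M{\mathfrak{M}}
\newcommand\m{\mathfrak{m}}
\newcommand\Ser{\mathfrak{S}}
\newcommand\Int{\mathfrak{J}}
\newcommand\vd{\mathbf{d}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\tG{\widetilde{G}}
\newcommand\tD{\widetilde{\mathcal{D}}}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
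\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}

\setcounter{tocdepth}{1}

\title[Forms in quasi-polynomially many variables]{Forms of differing degrees in quasi-polynomially many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Let $G$ be a system of $T$ polynomials of degrees between $2$ and $D$ over
  the integers of a number field, with non-singular leading forms. We prove
  that the Hardy--Littlewood formula for the equations $G(x)=m$ holds for
  almost all $m$, with a power saving, as soon as the number of variables
  exceeds $\exp(C\log D\log(DT))$. Here $C$ is an absolute constant, so the
  bound is independent of the field. Arguments based on Weyl differencing need
  a number of variables exponential in $D$.

  In the same range we deduce the Hasse principle and weak approximation for
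  all smooth complete intersections of the shape $F(x)=H(y)$, and the existence
  of simultaneous prime values. Weyl differencing is replaced by an iteration
  that compares the number of values of a system with the number of values of
  its directional derivatives.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main result}
Throughout, $K$ is a number field, $n=[K:\QQ]$, and $\OO$ is the ring of
integers of $K$. Let $G=(G_1,\ldots,G_T)$ consist of polynomials in
$\OO[x_1,\ldots,x_s]$ of degrees
\[
  2\leq d_1\leq\cdots\leq d_T=D .
\]
Let $F=(F_1,\ldots,F_T)$ be their leading forms and put $\DD:=d_1+\cdots+d_T$.

The circle method counts the solutions of $G(x)=m$ when $s$ is large. For equal
degrees this is due to Birch \cite{Birch} over $\QQ$ and to Skinner
\cite{Skinner} over $K$. Differing degrees were treated by Schmidt
\cite{Schmidt} and by Browning and Heath-Brown \cite{BHB} over $\QQ$, and by
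Frei and Madritsch \cite{FM} over $K$. For non-singular systems, a number of
variables linear in $\DD$ is expected to suffice. All of these theorems,
however, require more than $2^D$.

Later work has improved the factor in front of $2^D$. Rydin Myerson \cite{RM}
made it linear in $T$ for generic systems of equal degree. For one form over
$\QQ$, Browning and Prendiville \cite{BP} reduced it slightly, and Diao and
Wurzinger \cite{DW} have now shown that $2^{D+1}-3$ variables suffice. Asking
for the formula only for almost all $m$ allows one to use Parseval's identity,
but this merely halves the number of variables in Birch's argument. The
exponential growth has been removed over function fields by Hase-Liu \cite{HL},
whose method relies on geometry over the constant field.

We remove the exponential growth over number fields, for arbitrary systems and
almost all $m$. Our measure of non-singularity is the least value $\rho$ of
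\[
  s-\dim\Big\{x\in\overline{K}^s : \sum_{j:\,d_j=d}\lambda_j\nabla F_j(x)=0\Big\},
\]
taken over all degrees $d$ that occur and all nonzero vectors
$(\lambda_j)_{j:\,d_j=d}$ over $\overline K$. In the notation of \cite{BHB,FM}
we have $\rho\geq s-\max_dB_d$. Put
\begin{equation}\label{eq:s0}
  k_0:=\left\lceil\frac{\log(3TD^3)}{\log(3/2)}\right\rceil
  \qquad\text{and}\qquad
  s_0:=T\binom{D+k_0}{k_0}.
\end{equation}

Let $V:=K\otimes_\QQ\RR=\prod_{v\mid\infty}K_v$. An \emph{admissible weight} is
a smooth, compactly supported function $w:V^s\to[0,1]$ such that, at every point
of its support, the Jacobian matrix of $F$ has rank $T$ over each archimedean
completion $K_v$. For $m\in\OO^T$ we consider
\[
  N(P;m):=\sum_{\substack{x\in\OO^s\\ G(x)=m}}w(x/P),
\]
and we abbreviate $P^{\pm\vd}m:=(P^{\pm d_j}m_j)_j$.

\begin{theorem}\label{thm:main}
  Suppose that $\rho\geq s_0$, and let $w$ be an admissible weight. Then there
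  is $\delta>0$ such that
  \[
    \sum_{m\in\OO^T}\left|N(P;m)-\Ser(m)\,\Int(P^{-\vd}m)\,P^{n(s-\DD)}\right|
    \ll P^{ns-\delta}
  \]
  as $P\to\infty$. Here $\Ser$ and $\Int$ are the singular series and the
  singular integral, defined in \eqref{eq:SJ}. Both converge absolutely.
\end{theorem}

There are $O(P^{n\DD})$ relevant values of $m$. By the theorem, all but
$O(P^{n\DD-\delta/2})$ of them satisfy the Hardy--Littlewood formula with error
$O(P^{n(s-\DD)-\delta/2})$. As in \cite{Skinner,FM}, the hypothesis does not
involve $n$. We have
\[
  s_0\leq T(D+1)^{k_0}=\exp\big(O(\log D\,\log(DT))\big).
\]
Thus $s_0=D^{O(\log D)}$ whenever $T\leq D^{O(1)}$, and $s_0=2^{o(D)}$ whenever
$T=2^{o(D)}$. For fixed $D$ we have $s_0\ll_D T(\log 2T)^D$. The constants have
not been optimised, and the result is of interest mainly for large $D$.

For a general system, Theorem \ref{thm:main} says nothing about an individual
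$m$, such as $m=0$. In particular, we do not prove the Hasse principle for all
smooth hypersurfaces in subexponentially many variables. We do obtain statements
free of exceptions when the variables separate into two blocks.

\subsection{Consequences}
A system of $T$ forms is \emph{non-singular} if its Jacobian matrix has rank $T$
at each nonzero common zero over $\overline K$. In that case, each of the cones
in the definition of $\rho$ meets $\{F=0\}$ only at the origin, and so has
dimension at most $T$. Hence
\begin{equation}\label{eq:nonsing}
  \rho\geq s-T\qquad\text{if $F$ is non-singular.}
\end{equation}
The first consequence is a local-global principle. We call $m\in\OO^T$
\emph{locally represented} by $F$ if it lies in $F(V^s)$ and in $F(\OO_\ppp^s)$
for every prime ideal $\ppp$. For $z\in V$, let $|z|$ be the largest of its
archimedean absolute values.

\begin{corollary}\label{cor:almostall}
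  Let $F$ be a system of forms with $\rho\geq s_0$. Then at most $o(P^{n\DD})$
  of the locally represented $m\in\OO^T$ with $|m_j|\leq P^{d_j}$ lie outside
  $F(\OO^s)$.
\end{corollary}

In the next result there is no exceptional set, and the forms $F_j$ and $H_j$
need not have any special shape.

\begin{theorem}\label{thm:split}
  Let $X\subseteq\PP_K^{s+s'-1}$ be the smooth complete intersection defined by
  a non-singular system
  \[
    F_j(x_1,\ldots,x_s)-H_j(y_1,\ldots,y_{s'})=0\qquad(1\leq j\leq T),
  \]
  where $F_j$ and $H_j$ are forms of degree $d_j$. If $s,s'\geq s_0+T$, then $X$
  satisfies the Hasse principle and weak approximation. If $X$ has points over
  all completions of $K$, then the system has $\gg P^{n(s+s'-\DD)}$ solutions
  over $\OO$ of size at most $P$.
\end{theorem}

The lower bound has the order of magnitude predicted by Manin's conjecture.
Finally, properties of typical integers pass to the values of $G$.

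\begin{corollary}\label{cor:values}
  Suppose that $\rho\geq s_0$.
  \begin{enumerate}
  \item If $\mathcal Z\subseteq\OO^T$ contains $o(P^{n\DD})$ elements $m$ with
    $|m_j|\leq P^{d_j}$, then $G(x)\in\mathcal Z$ for only $o(P^{ns})$ of the
    $x\in\OO^s$ of size at most $P$.
  \item If no prime ideal divides all values of $G_1\cdots G_T$, then there are
    $\gg P^{ns}(\log P)^{-T}$ points $x\in\OO^s$ of size at most $P$ for which
    $G_1(x),\ldots,G_T(x)$ are all prime elements of $\OO$.
  \end{enumerate}
\end{corollary}

\subsection{The method}
The central result is Proposition \ref{prop:expansion}. It says that $G$ takes
nearly $P^{n\DD}$ values on every fairly dense set of points of size $P$.

Consider one polynomial of degree $d$ over $\ZZ$, and suppose that it takes only
$P^\kappa$ values. Its restriction to a line $x+tv$ is determined by its values
at $d$ points $t_0,\ldots,t_{d-1}$. The first $i$ of these values determine the
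next one modulo $\prod_{l<i}(t_i-t_l)$. For random $t_l$ this leaves about
$P^{\max(\kappa-i,0)}$ possibilities. It follows that the derivatives in the
direction $v$ also take few values jointly, and they have lower degree on
average. After $O(\log(DT))$ repetitions we contradict the trivial lower bound
for independent linear forms. Each repetition multiplies the number of
polynomials by at most $D$, which explains the size of $s_0$.

Several ingredients have well-known ancestors. The divisor bound is applied to
differences as in Gallagher's larger sieve \cite{Gallagher}. Recovering a
polynomial point by point from short lists resembles the argument of Ta-Shma,
Zuckerman and Safra \cite{TZS}. The gain of a constant factor from each new
direction is reminiscent of Bourgain's work on sets containing a $k$-plane in
every direction \cite{Bourgain}. To pass from Proposition \ref{prop:expansion}
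to Theorem \ref{thm:main}, we average over shifts as in Vinogradov's method, and
we use the duality argument of Hal\'asz and Montgomery on the major arcs.

Section \ref{sec:free} contains the algebraic preparation and Section
\ref{sec:iteration} the iteration. The minor arcs are treated in Section
\ref{sec:minor}, and the major arcs in Sections \ref{sec:series} and
\ref{sec:integral}. The results stated above are deduced in Section
\ref{sec:proofs}.

\subsection{Further notation}
The norm $|\cdot|$ on $V$ is submultiplicative, and we extend it to vectors by
taking the maximum. The set $\OO(P):=\{z\in\OO:|z|\leq P\}$ has $\asymp P^n$
elements. Let $\OO^\vee$ be the inverse different. Its nonzero elements satisfy
$|a|\gg1$. For $\alpha\in V$ we put
\[
  \|\alpha\|:=\min_{a\in\OO^\vee}|\alpha-a|
  \qquad\text{and}\qquad
  \Phi(\alpha):=e^{2\pi i\Tr(\alpha)}.
\]
The dual group of $\OO^T$ is $\TT:=(V/\OO^\vee)^T$. In integrals over points, the
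measure on $V$ gives $\OO$ covolume $1$. In integrals over frequencies, it gives
$\OO^\vee$ covolume $1$.

For $\gamma\in K^T$ let $\aaa_\gamma:=\{u\in\OO:u\gamma\in(\OO^\vee)^T\}$, and
let $\Sigma(\gamma)$ be the mean of $\Phi(\gamma\cdot G(x))$ over
$x\in(\OO/\aaa_\gamma)^s$. For $\zeta\in V^T$ let
$J(\zeta):=\int_{V^s}w(x)\Phi(\zeta\cdot F(x))\dd x$. We define
\begin{equation}\label{eq:SJ}
  \Ser(m):=\sum_{\gamma\in(K/\OO^\vee)^T}\Sigma(\gamma)\Phi(-\gamma\cdot m),
  \qquad
  \Int(\mu):=\int_{V^T}J(\zeta)\Phi(-\zeta\cdot\mu)\dd\zeta .
\end{equation}
Since $F$ is a submersion on the support of $w$, the function $\Int$ is the
smooth, compactly supported density of the image of $w(x)\dd x$ under $F$.

The parameter $P$ is always sufficiently large. Implied constants may depend on
$K$, $G$, $w$ and on fixed auxiliary parameters such as $\epsilon$.

\section{Free systems}\label{sec:free}

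In this section and the next, a system may also contain polynomials of degree
$1$. For $v\in K^s$ we write $\partial_v$ for the derivative in the direction
$v$. Given $k\geq0$, we call $G$ \emph{$k$-free} if there are
$v_1,\ldots,v_k\in\OO^s$ for which the linear forms
\begin{equation}\label{eq:linearforms}
  \partial_{v_1}^{\mu_1}\cdots\partial_{v_k}^{\mu_k}F_j
  \qquad\big(1\leq j\leq T,\ \mu\in\ZZ_{\geq0}^k,\ \mu_1+\cdots+\mu_k=d_j-1\big)
\end{equation}
are linearly independent. For $k=0$, this means that the $F_j$ of degree $1$ are
linearly independent. A subsystem of a $k$-free system is $k$-free. If $G$ is
$k$-free with $k\geq1$, then the vectors $\nabla F_j(v_1)$ are independent, so
the Jacobian matrices of $F$ and $G$ have generic rank $T$.

For $v\in\OO^s$ we expand
\[
  G_j(x+tv)=\sum_{i=0}^{d_j-1}G_{j,i}(x)\,t^i+F_j(v)\,t^{d_j}.
\]
The \emph{derived system} $\tG$ in the direction $v$ consists of all the
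$G_{j,i}\in\OO[x]$. Knowing $\tG(x)$ is the same as knowing the polynomials
$G_j(x+tv)\in\OO[t]$. We put
\[
  \DD(G):=\sum_jd_j\qquad\text{and}\qquad\EE(G):=\sum_jd_j(d_j-1).
\]

\begin{lemma}\label{lem:derived}
  Let $G$ be $k$-free with respect to $v_1,\ldots,v_k$, where $k\geq1$. Then the
  derived system $\tG$ in the direction $v_k$ is $(k-1)$-free, and
  \[
    \DD(\tG)=\sum_j\frac{d_j+1}{2}\,d_j,\qquad
    \EE(\tG)=\frac23\sum_j\frac{d_j+1}{2}\,d_j(d_j-1).
  \]
\end{lemma}

\begin{proof}
  Since $\partial_{v_k}^{d_j-1}F_j\neq0$, the polynomial $G_{j,i}$ has degree
  $d_j-i$ and leading form $\partial_{v_k}^iF_j/i!$. Up to nonzero factors, the
  linear forms attached to $\tG$ and $v_1,\ldots,v_{k-1}$ are therefore those in
  \eqref{eq:linearforms}. The two formulae follow by summing $b$ and $b(b-1)$
  over $1\leq b\leq d_j$.
\end{proof}

\begin{lemma}\label{lem:free}
  If all $d_j\geq2$, $k\geq1$ and $\rho\geq T\binom{D+k}{k}$, then $G$ is
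  $k$-free.
\end{lemma}

\begin{proof}
  The number of forms in \eqref{eq:linearforms} is
  $R=\sum_j\binom{d_j+k-2}{k-1}\leq\rho$. Working over $\overline K$, let
  $Z\subseteq\PP^{R-1}\times\mathbb A^{sk}$ be the variety of pairs
  $(\lambda,(v_1,\ldots,v_k))$ for which $\lambda=(\lambda_{j,\mu})$ is a linear
  relation among these forms.

  Fix $\lambda$, and let $d$ be the largest $d_j$ for which some
  $\lambda_{j,\mu}$ is nonzero. The fibre $Z_\lambda$ is defined by $s$
  polynomials in $v_1,\ldots,v_k$ of degree at most $d-1$. Their parts of degree
  $d-1$ define a cone $C$, and $\dim Z_\lambda\leq\dim C$.

  Choose $c\in\overline K^k$ such that the numbers
  $\lambda_j':=\sum_\mu\lambda_{j,\mu}c^\mu$ with $d_j=d$ are not all zero. Let
  $L$ be the $s$-dimensional space of all $(c_1y,\ldots,c_ky)$. The linear form
  $\partial_y^{d-1}F_j$ has coefficient vector $(d-1)!\,\nabla F_j(y)$, so
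  $C\cap L$ is given by $\sum_{j:\,d_j=d}\lambda'_j\nabla F_j(y)=0$. Hence
  $\dim(C\cap L)\leq s-\rho$. Every component of $C$ meets $L$ at the origin, and
  thus $\dim C\leq sk-\rho$.

  It follows that $\dim Z\leq R-1+sk-\rho<sk$. As $\OO^{sk}$ is Zariski dense in
  $\mathbb A^{sk}$, it contains a point outside the projection of $Z$.
\end{proof}

\section{The iterative argument}\label{sec:iteration}

The goal of this section is the following lower bound for value sets. It needs
no hypothesis on singular loci.

\begin{proposition}\label{prop:expansion}
  Let $G$ be $k$-free and let $\eta>0$. There is $c>0$ such that, for all large
  $P$, every set $A\subseteq\OO(P)^s$ with $\#A\geq P^{n(s-c)}$ satisfies
  \[
    \#G(A)\geq P^{n\left(\DD(G)-(2/3)^k\EE(G)-\eta\right)}.
  \]
\end{proposition}

The only arithmetic input is the divisor bound, in the following form (see
\cite[Lemma 4.2]{FM}). If $z\in\OO$ is nonzero and $|z|\leq P^{O(1)}$, then
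\begin{equation}\label{eq:divisor}
  \#\{u\in\OO(2P):u\mid z\}\ll_\epsilon P^\epsilon .
\end{equation}
We first make the value set regular. Write $G_{<j}:=(G_1,\ldots,G_{j-1})$.

\begin{lemma}\label{lem:regular}
  Let $A\subseteq\OO(P)^s$ be non-empty. There are a subset $A_1\subseteq A$ with
  $\#A_1\gg(\log P)^{-T}\#A$ and numbers $\kappa_j\in[0,d_j]$ such that the sets
  \[
    Y_j(y):=\{G_j(y'):y'\in A_1,\ G_{<j}(y')=G_{<j}(y)\}
  \]
  satisfy $\#Y_j(y)\asymp P^{n\kappa_j}$ for all $y\in A_1$ and all $j$. In
  particular, $\#G(A)\gg P^{n(\kappa_1+\cdots+\kappa_T)}$.
\end{lemma}

\begin{proof}
  Take $j=T,T-1,\ldots,1$ in turn. At stage $j$, sort the remaining points $y$
  by the dyadic range of $\#Y_j(y)$, computed within the remaining set, and keep
  the largest class. There are $O(\log P)$ classes, since
  $1\leq\#Y_j(y)\ll P^{nd_j}$. Whether $y$ is kept at stage $j$ depends only on
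  $G_{<j}(y)$. For the surviving $y$, this stage therefore changes none of the
  sets $Y_{j'}(y)$ with $j'\geq j$. The last assertion follows by choosing the
  coordinates of a point of $G(A_1)$ one after another.
\end{proof}

The next lemma bounds the number of restrictions of $G$ to lines.

\begin{lemma}\label{lem:lines}
  Fix $v\in\OO^s$ and $c>0$ with $\xi:=(D+3)c<1$, and let $C:=1+|v|$. Let
  $A\subseteq\OO(P)^s$ satisfy $\#A\geq P^{n(s-c)}$, and take $\kappa_j$ from
  Lemma \ref{lem:regular}. Then there is a set $A_2\subseteq\OO(CP)^s$ with
  $\#A_2\geq P^{n(s-(D+2)c)}$ such that, for each $1\leq r\leq T$,
  \[
    \#\Big\{\big(G_j(x+tv)\big)_{j\leq r}\in\OO[t]^r:x\in A_2\Big\}
    \ll P^{n\DD(G)\xi}\prod_{j\leq r}P^{n\kappa_j(d_j+1)/2}.
  \]
\end{lemma}

\begin{proof}
  A \emph{configuration} is a tuple
  $(x,t_0,\ldots,t_D)\in\OO(CP)^s\times\OO(P)^{D+1}$ with $x+t_iv\in A_1$ for all
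  $i$. There are $\#A_1\cdot\#\OO(P)$ pairs $(x,t)\in\OO(CP)^s\times\OO(P)$ with
  $x+tv\in A_1$. By H\"older's inequality, the number of configurations is
  \begin{equation}\label{eq:configs}
    \gg P^{n(s+D+1-(D+1)c)}(\log P)^{-T(D+1)}.
  \end{equation}
  Given a configuration, $1\leq j\leq T$ and $1\leq i\leq D$, put $y:=x+t_iv$ and
  \[
    R_{j,i}:=\#\Big\{z\in Y_j(y):z\neq G_j(y),\ \prod_{l<i}(t_i-t_l)\ \text{ divides }\ z-G_j(y)\Big\}.
  \]
  The configuration is determined by $y$, by $t_i,\ldots,t_D$, and by the $i$
  differences $t_i-t_l$ with $l<i$. Once $y$ and $z$ are fixed,
  \eqref{eq:divisor} leaves $O(P^\epsilon)$ choices for these differences. The
  sum of $R_{j,i}$ over all configurations is therefore
  \[
    \ll P^{n(s+D+1-i+\kappa_j)+\epsilon}.
  \]
  Call a configuration \emph{good} if the $t_i$ are distinct and
  $R_{j,i}\leq P^{n(\kappa_j-i+\xi)}$ for all $j$ and $i$. The number of other
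  configurations is
  \[
    \ll P^{n(s+D)}+P^{n(s+D+1-\xi)+\epsilon},
  \]
  which is negligible compared with \eqref{eq:configs} if $\epsilon<c$. We may
  thus fix distinct $t_0,\ldots,t_D$ such that the set $A_2$ of all $x$ that
  complete them to a good configuration has at least $P^{n(s-(D+2)c)}$ elements.

  Write $g_j(t):=G_j(x+tv)$. We count the tuples $(g_1,\ldots,g_r)$ arising from
  $x\in A_2$. The coefficient of $t^{d_j}$ in $g_j$ is fixed, so $g_j$ is
  determined by $g_j(t_0),\ldots,g_j(t_{d_j-1})$. Suppose that
  $g_1,\ldots,g_{j-1}$ and $g_j(t_0),\ldots,g_j(t_{i-1})$ are known.

  The polynomials $g_1,\ldots,g_{j-1}$ determine the set $Y_j(x+t_iv)$, which
  contains $g_j(t_i)$. Moreover, the difference of two candidates for $g_j$
  vanishes at $t_0,\ldots,t_{i-1}$, and so is divisible by $\prod_{l<i}(t-t_l)$
  in $\OO[t]$. Hence $g_j(t_i)$ is known modulo $\prod_{l<i}(t_i-t_l)$. For
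  $i\geq1$, the bound on $R_{j,i}$ for any one $x\in A_2$ with the given data now
  shows that there are at most $1+P^{n(\kappa_j-i+\xi)}$ possibilities for
  $g_j(t_i)$. For $i=0$ there are $O(P^{n\kappa_j})$.

  The number of tuples is therefore
  \[
    \ll\prod_{j\leq r}\ \prod_{i=0}^{d_j-1}P^{n(\max(\kappa_j-i,0)+\xi)}.
  \]
  The function $\kappa\mapsto\sum_{i=0}^{d-1}\max(\kappa-i,0)$ is convex, and it
  agrees with $\kappa(d+1)/2$ at $\kappa=0$ and at $\kappa=d$. So it is at most
  $\kappa(d+1)/2$ on $[0,d]$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:expansion}]
  We use induction on $k$, for all systems at once. Let $k=0$, and suppose that
  exactly $r$ of the $G_j$ have degree $1$. Their leading forms are independent,
  so every fibre of $G$ contains $O(P^{n(s-r)})$ points of $\OO(P)^s$. Thus
  $\#G(A)\gg P^{n(r-c)}$. This suffices, because
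  $\DD(G)-\EE(G)=\sum_jd_j(2-d_j)\leq r$.

  Now let $k\geq1$. Order the system so that $d_1\leq\cdots\leq d_T$, and take
  $v:=v_k$. For each $r\leq T$, the system derived from $(G_1,\ldots,G_r)$ is
  $(k-1)$-free by Lemma \ref{lem:derived}. Let $c_r$ be the constant that the
  inductive hypothesis provides for this system and $\eta/3$. Choose $c$ so small
  that $\xi=(D+3)c$ is less than $1$, than every $c_r$, and than
  $\eta/(3\DD(G))$.

  Given $A$, construct $\kappa_j$ and $A_2$ as above. The inductive hypothesis
  applies to $A_2$, with $CP$ in place of $P$. Put
  \[
    b_j:=d_j-(2/3)^kd_j(d_j-1)-\kappa_j .
  \]
  We compare the inductive lower bound with the upper bound of Lemma
  \ref{lem:lines}, using the formulae in Lemma \ref{lem:derived}. This gives
  \[
    B_r:=\sum_{j\leq r}\frac{d_j+1}{2}\,b_j\leq\frac{2\eta}{3}+o(1)\leq\frac{5\eta}{6}
    \qquad(1\leq r\leq T).
  \]
  The numbers $\omega_j:=2/(d_j+1)$ are non-increasing and at most $1$. With
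  $\omega_{T+1}:=0$, summation by parts yields
  \[
    \sum_{j=1}^Tb_j=\sum_{r=1}^T(\omega_r-\omega_{r+1})B_r\leq\frac{5\eta}{6}.
  \]
  Hence $\sum_j\kappa_j\geq\DD(G)-(2/3)^k\EE(G)-5\eta/6$, and Lemma
  \ref{lem:regular} completes the induction.
\end{proof}

From now on we assume the hypotheses of Theorem \ref{thm:main}. By Lemma
\ref{lem:free}, the system $G$ is $k_0$-free. We fix $v:=v_{k_0}$, let $\tG$ be
the derived system in this direction, and put $\tD:=\DD(\tG)$. We also fix
$C\geq1$ such that $|x|\leq C$ on the support of $w$.

\begin{lemma}\label{lem:heavy}
  Let $E$ be the set of $x\in\OO(CP)^s$ for which
  \[
    \#\{x'\in\OO(CP)^s:\tG(x')=\tG(x)\}>P^{n(s-\tD+1/6)}.
  \]
  Then $\#E\ll P^{ns-\delta_1}$ for some $\delta_1\in(0,1/2)$.
\end{lemma}

\begin{proof}
  The definition of $E$ gives $\#\tG(E)\ll P^{n(\tD-1/6)}$. On the other hand,
  $\tG$ is $(k_0-1)$-free, and \eqref{eq:s0} gives
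  \[
    (2/3)^{k_0-1}\EE(\tG)\leq\frac{1}{2TD^3}\sum_j\frac{d_j^3-d_j}{3}<\frac16 .
  \]
  For small $\eta$, the set $E$ therefore violates the conclusion of Proposition
  \ref{prop:expansion} for $\tG$. Hence $\#E<(CP)^{n(s-c)}$.
\end{proof}

\section{Minor arcs}\label{sec:minor}

Let $\M$ be the set of $\alpha\in\TT$ for which there is a nonzero $q\in\OO$
with
\[
  |q|\leq P^{1/5}\qquad\text{and}\qquad\|q\alpha_j\|\leq P^{3/4-d_j}\quad(1\leq j\leq T),
\]
and let $\m:=\TT\smallsetminus\M$. Put $U:=P^{1/2}$ and $W(x):=w(x/P)$. We remove
the set $E$ from the weight and then average along $v$:
\[
  W_0(y):=\frac{1}{\#\OO(U)}\sum_{\substack{t\in\OO(U)\\ y-tv\notin E}}W(y-tv)
  \qquad(y\in\OO^s).
\]
Both $W$ and $W_0$ take values in $[0,1]$. Since
$W(y-tv)=W(y)+O(P^{-1/2})$, Lemma \ref{lem:heavy} shows that
\begin{equation}\label{eq:weights}
  \sum_{y\in\OO^s}|W(y)-W_0(y)|^2\leq\sum_{y\in\OO^s}|W(y)-W_0(y)|\ll P^{ns-\delta_1}.
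\end{equation}
The corresponding exponential sums are
\[
  S(\alpha):=\sum_{x\in\OO^s}W(x)\Phi(\alpha\cdot G(x)),\qquad
  S_0(\alpha):=\sum_{x\in\OO^s}W_0(x)\Phi(\alpha\cdot G(x)).
\]
Only $S_0$ will be estimated on $\m$. Put $\Delta_j:=P^{21/20-d_j}$.

\begin{lemma}\label{lem:bohr}
  If $\alpha\in\m$, then there are $O(P^{3n/10})$ elements $u\in\OO(2U)$ such
  that $\|u\alpha_j\|\leq\Delta_j$ for all $j$.
\end{lemma}

\begin{proof}
  Lift $\alpha$ to $V^T$. For each such $u$, write $u\alpha_j=a_j(u)+e_j(u)$ with
  $a_j(u)\in\OO^\vee$ and $|e_j(u)|\leq\Delta_j$. For two such elements $u,u'$,
  the quantity
  \[
    ue_j(u')-u'e_j(u)=u'a_j(u)-ua_j(u')
  \]
  lies in $\OO^\vee$ and has norm at most $4U\Delta_j=o(1)$. It therefore
  vanishes. Taking $u'\neq0$, as we may, we find $z_j\in V$ with $e_j(u)=uz_j$
  for all $u$ under consideration.

  These $u$ lie in the unit ball of the norm
  \[
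    \nu(u):=\max\Big\{\frac{|u|}{2U},\ \max_j\frac{|uz_j|}{\Delta_j}\Big\}
  \]
  on the $n$-dimensional real vector space $V$. Two distinct ones satisfy
  $\nu(u-u')>\frac12P^{-3/10}$, since otherwise $q:=u-u'$ would show that
  $\alpha\in\M$. A comparison of volumes finishes the proof.
\end{proof}

\begin{lemma}\label{lem:minor}
  We have
  \[
    \int_\m|S_0(\alpha)|^2\dd\alpha\ll P^{n(2s-\DD-1/30)}.
  \]
\end{lemma}

\begin{proof}
  Let $\psi\in L^2(\m)$ have norm $1$. For a tuple
  $c=(c_{j,i})_{1\leq j\leq T,\,0\leq i<d_j}$ over $\OO$, let $g_c(t)$ be the
  vector with coordinates $\sum_{i<d_j}c_{j,i}t^i+F_j(v)t^{d_j}$. Put
  \[
    \Theta_c(\alpha):=\frac1{\#\OO(U)}\sum_{t\in\OO(U)}\Phi(\alpha\cdot g_c(t)),
    \qquad Z(c):=\int_\m\psi(\alpha)\Theta_c(\alpha)\dd\alpha .
  \]
  Then $\int_\m\psi S_0=\sum_{x\notin E}W(x)Z(\tG(x))$. By Cauchy's inequality
  and the definition of $E$,
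  \begin{equation}\label{eq:duality}
    \Big|\int_\m\psi S_0\Big|^2\ll P^{ns}\cdot P^{n(s-\tD+1/6)}\sum_c|Z(c)|^2 .
  \end{equation}
  Here we restrict $c$ by $|c_{j,i}|\ll P^{d_j-i}$ for $i\geq1$, and let the
  $c_{j,0}$ run over all of $\OO$. Parseval's identity in the $c_{j,0}$ gives
  \begin{equation}\label{eq:parseval}
    \sum_c|Z(c)|^2=\int_\m|\psi(\alpha)|^2\sum_{c:\,c_{1,0}=\cdots=c_{T,0}=0}|\Theta_c(\alpha)|^2\dd\alpha .
  \end{equation}
  The inner sum has $O(P^{n(\tD-\DD)})$ terms.

  Since $d_j\geq2$, each $c_{j,1}$ is a variable of summation. We majorise its
  range by $\varphi(c_{j,1}/P^{d_j-1})$, with a fixed non-negative Schwartz
  function $\varphi$ on $V$, and expand the square as a sum over
  $t,t'\in\OO(U)$. With $u:=t-t'$, Poisson summation gives
  \[
    \sum_{b\in\OO}\varphi(b/P^{d_j-1})\Phi(u\alpha_jb)
    \ll P^{n(d_j-1)}\big(1+P^{d_j-1}\|u\alpha_j\|\big)^{-20n}.
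  \]
  This saves a factor $P^{n}$ unless $\|u\alpha_j\|\leq\Delta_j$ for all $j$. By
  Lemma \ref{lem:bohr}, the latter holds only for a proportion
  $O(P^{3n/10}U^{-n})=O(P^{-n/5})$ of the pairs $(t,t')$.

  Summing trivially over the $c_{j,i}$ with $i\geq2$, we find that
  \eqref{eq:parseval} is $O(P^{n(\tD-\DD-1/5)})$. We insert this in
  \eqref{eq:duality} and take the supremum over $\psi$.
\end{proof}

\section{Major arcs: singular series}\label{sec:series}

The usual proof of convergence for the singular series goes through Weyl
differencing, so it is not available in our range. We use the following three
known facts instead. We write $\lct$ for the log canonical threshold.

\begin{enumerate}
\item[(a)] Let $f\in\mathbb F_q[x_1,\ldots,x_s]$ have degree $d\geq2$, less than
  the characteristic. Suppose that the gradient of its leading form vanishes on
  a set of codimension at least $\rho$. Then
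  $\sum_{x\in\mathbb F_q^s}\chi(f(x))\ll_{s,d}q^{s-\rho/2}$ for every non-trivial
  additive character $\chi$. This follows from Deligne's bound
  \cite[Th\'eor\`eme 8.4]{Deligne} by slicing; compare \cite[Lemma 7]{BHBq}.
\item[(b)] An ideal with an isolated zero of Hilbert--Samuel multiplicity $e$ on
  a smooth complex variety of dimension $r$ has $\lct\geq r\,e^{-1/r}$ at that
  zero \cite{dFEM}. The threshold at a point does not increase under restriction
  to a smooth subvariety through that point \cite[Section 9.5]{Lazarsfeld}.
\item[(c)] Let $h_1,\ldots,h_b\in\OO[z_1,\ldots,z_a]$ generate an ideal with
  $\lct>\Lambda>0$ at each of its complex zeros. Then
  \[
    \vol\{z\in\OO_\ppp^a:h_1(z),\ldots,h_b(z)\in\ppp^l\}\ll(\N\ppp)^{-\Lambda l},
  \]
  uniformly in $\ppp$ and $l$. Indeed, on a log resolution one sees that
  $\int_{\OO_\ppp^a}\max_i|h_i(z)|_\ppp^{-\Lambda}\dd z$ is finite for every
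  $\ppp$, where the maximum is taken before raising to the power $-\Lambda$.
  Denef's formula bounds this integral uniformly at the primes of good
  reduction; see \cite{Denef,VZ}.
\end{enumerate}

\begin{lemma}\label{lem:series}
  The series $\sum_{\gamma\in(K/\OO^\vee)^T}|\Sigma(\gamma)|\N\aaa_\gamma$
  converges.
\end{lemma}

\begin{proof}
  Let $A(\aaa)$ be the sum of $|\Sigma(\gamma)|$ over all $\gamma$ with
  $\aaa_\gamma=\aaa$. This function is multiplicative, so it is enough to prove
  that
  \begin{equation}\label{eq:A}
    A(\ppp^l)\ll(\N\ppp)^{-3l}
  \end{equation}
  uniformly in $\ppp$ and $l\geq1$. Since $k_0\geq8$, we have
  $\rho\geq s_0\geq12TD$. In particular, $\rho\geq2(T+3)$ and
  $\rho>3(T+3)(D-1)$.

  Fix a primitive additive character $\chi$ of $\OO/\ppp^l$. The characters
  $m\mapsto\Phi(\gamma\cdot m)$ with $\aaa_\gamma=\ppp^l$ are exactly the
  characters $m\mapsto\chi(\lambda\cdot m)$ with $\lambda\in(\OO/\ppp^l)^T$
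  nonzero modulo $\ppp$.

  Let $l=1$. The codimension bounds that define $\rho$ remain valid modulo all
  but finitely many $\ppp$. The leading form of $\lambda\cdot G$ is a non-trivial
  combination of the $F_j$ of a single degree. So (a) gives
  $A(\ppp)\ll(\N\ppp)^{T-\rho/2}$, as required.

  Let $l\geq2$. Averaging over shifts of $x$ by multiples of
  $\ppp^{\lceil l/2\rceil}$ shows that $|\Sigma(\gamma)|$ is at most the
  proportion of $x$ satisfying
  \[
    \sum_j\lambda_j\nabla G_j(x)\equiv0\pmod{\ppp^{\lfloor l/2\rfloor}}.
  \]
  After scaling by a unit, some coordinate of $\lambda$ equals $1$. In each of
  the $T$ resulting affine charts, let $I$ be the ideal in the variables
  $(\lambda,x)$ generated by the $s$ coordinates of
  $\sum_j\lambda_j\nabla G_j(x)$. We claim that $\lct I\geq\rho/(D-1)$ at every
  complex zero $(\lambda,x)$.

  To see this, put $f:=\lambda\cdot G$. Choose a subspace $L\subseteq\CC^s$ of
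  dimension $\rho$ on which the gradient of the leading form of $f$ vanishes only
  at the origin. The restrictions to $x+L$ of the partial derivatives of $f$ have
  degree at most $D-1$ and no common zero at infinity. By B\'ezout's theorem, $x$
  is an isolated zero of multiplicity at most $(D-1)^\rho$. The claim now follows
  from (b).

  We may therefore use (c) with $\Lambda=3(T+3)$. Since
  $\lfloor l/2\rfloor\geq l/3$, we obtain
  \[
    A(\ppp^l)\ll(\N\ppp)^{lT-\Lambda\lfloor l/2\rfloor}\leq(\N\ppp)^{-3l},
  \]
  which is \eqref{eq:A}.
\end{proof}

It follows that $\Ser(m)=\prod_\ppp\sigma_\ppp(m)$ is bounded. Here $\sigma_\ppp$
is the sum of the terms of \eqref{eq:SJ} in which $\aaa_\gamma$ is a power of
$\ppp$. This is an absolutely convergent Fourier series on $\OO_\ppp^T$, so
$\sigma_\ppp$ is a continuous density for the image of Haar measure under
$G:\OO_\ppp^s\to\OO_\ppp^T$.

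\begin{lemma}\label{lem:positive}
  There is a finite set $\mathcal S_0$ of prime ideals such that
  $\prod_{\ppp\notin\mathcal S}\sigma_\ppp(m)\geq1/2$ for all $m$ and all
  $\mathcal S\supseteq\mathcal S_0$. Moreover, $\sigma_\ppp(G(x))>0$ if the
  Jacobian matrix of $G$ has rank $T$ over $K_\ppp$ at $x\in\OO_\ppp^s$, and
  $\Int(F(x))>0$ if $w(x)>0$.
\end{lemma}

\begin{proof}
  The first assertion follows from \eqref{eq:A}. In the other two cases, the
  implicit function theorem shows that the image measure dominates a positive
  multiple of Haar measure near the point in question. The densities are
  continuous, so they are positive there.
\end{proof}

\section{Major arcs: singular integral}\label{sec:integral}

For $\zeta\in V^T$, put
\[
  J_P(\zeta):=\int_{V^s}w(x)\,\Phi\big(\zeta\cdot P^{-\vd}G(Px)\big)\dd x .
\]
The coefficients of $P^{-\vd}G(Px)-F(x)$ are $O(1/P)$, and $w$ is admissible.
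Integration by parts gives the first of the estimates
\begin{equation}\label{eq:J}
  J_P(\zeta),\,J(\zeta)\ll_B(1+|\zeta|)^{-B},\qquad
  J_P(\zeta)-J(\zeta)\ll_BP^{-1/2}(1+|\zeta|)^{-B},
\end{equation}
valid for every $B>0$. The second follows on combining the first with the
trivial bound $J_P(\zeta)-J(\zeta)\ll|\zeta|/P$.

We have to evaluate $S$ on the difference set $\M-\M$. If $\alpha$ is a
difference of two elements of $\M$, then the product $q$ of their denominators
provides a decomposition
\begin{equation}\label{eq:decomp}
  \alpha=\gamma+\theta,\qquad q\gamma\in(\OO^\vee)^T,\qquad
  0<|q|\leq P^{2/5},\qquad|q\theta_j|\leq2P^{19/20-d_j}.
\end{equation}
Some conjugates of $q$ may be very small, so we work with $q\theta$ and assume no
bound on $\theta$ itself.

\begin{lemma}\label{lem:poisson}
  If \eqref{eq:decomp} holds with $q\in\OO$, then for every $B>0$,
  \[
    S(\alpha)=P^{ns}\,\Sigma(\gamma)\,J_P(P^{\vd}\theta)+O_B(P^{-B}).
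  \]
\end{lemma}

\begin{proof}
  The function $\Phi(\gamma\cdot G(x))$ is periodic modulo $q$. Expanding it in
  characters and applying Poisson summation, we get
  \[
    S(\alpha)=\sum_{b\in(\OO^\vee)^s}c_b\int_{V^s}W(x)e^{2\pi if_b(x)}\dd x,
    \qquad f_b(x):=\Tr\big(\theta\cdot G(x)+b\cdot x/q\big),
  \]
  where $|c_b|\leq1$ and $c_0=\Sigma(\gamma)$. The term $b=0$ is the main term.

  Let $b\neq0$, so that $|b|\gg1$. Choose an index $l$ and $z\in V$ with
  $|z|\leq1$ and $\Tr(b_lz)\geq|b|$. Let $\partial$ be the derivative along the
  vector of $V^s$ with $l$-th entry $qz$ and all other entries zero. On the
  support of $W$, the bounds in \eqref{eq:decomp} give
  \[
    \partial f_b=\Tr(b_lz)+O(P^{-1/20})\gg|b|,\qquad
    \partial^{r+1}f_b\ll_rP^{-3r/5},\qquad\partial^rW\ll_rP^{-3r/5}
  \]
  for all $r\geq1$. After $r$ integrations by parts, the integral is
  $O_r(P^{ns-3r/5}|b|^{-r})$. We sum over $b$, with $r$ large.
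\end{proof}

The expected approximation to $S$ is the function
\[
  S^\sharp(\alpha):=P^{ns}\sum_{\gamma\in K^T}\Sigma(\gamma)\,J\big(P^{\vd}(\alpha-\gamma)\big)
\]
on $\TT$. By Lemma \ref{lem:series} and \eqref{eq:J}, it is $O(P^{ns})$.
Unfolding the integral gives
\begin{equation}\label{eq:coefficients}
  \int_\TT S^\sharp(\alpha)\Phi(-\alpha\cdot m)\dd\alpha
  =\Ser(m)\,\Int(P^{-\vd}m)\,P^{n(s-\DD)}.
\end{equation}

\begin{lemma}\label{lem:major}
  We have
  \[
    \int_{\M-\M}|S|\ll P^{n(s-\DD)}\qquad\text{and}\qquad
    \int_\TT|1_\M S-S^\sharp|^2\ll P^{n(2s-\DD)-1/10}.
  \]
\end{lemma}

\begin{proof}
  By Lemma \ref{lem:poisson}, the first integral is at most
  \[
    P^{ns}\sum_{\gamma\in(K/\OO^\vee)^T}|\Sigma(\gamma)|\int_{V^T}|J_P(P^\vd\theta)|\dd\theta+O_B(P^{-B}).
  \]
  This is $O(P^{n(s-\DD)})$ by Lemma \ref{lem:series} and \eqref{eq:J}.

  Call a pair $(\gamma,\theta)$ \emph{central} if $\N\aaa_\gamma\leq P^{1/10}$
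  and $|P^\vd\theta|\leq P^{1/10}$. Let $\mathfrak C\subseteq\TT$ be the set of
  the corresponding points $\gamma+\theta$. Taking $q=\N\aaa_\gamma$, we see that
  $\mathfrak C\subseteq\M$ and that central pairs satisfy \eqref{eq:decomp}.

  Each point of $\mathfrak C$ comes from only one central pair, with $\gamma$
  taken modulo $(\OO^\vee)^T$. Indeed, if $\gamma+\theta=\gamma'+\theta'$, then
  $qq'(\gamma-\gamma')$ is an element of $(\OO^\vee)^T$ of norm $o(1)$, and hence
  zero.

  The non-central pairs contribute $O(P^{n(s-\DD)-1/10})$ to the last display,
  and also to its analogue with $J$ in place of $J_P$. This bounds the integral
  of $|S|$ over $\M\smallsetminus\mathfrak C$, as well as the $L^1$-norm of the
  non-central terms of $S^\sharp$. On $\mathfrak C$ we compare $S$ with the
  central term of $S^\sharp$, using Lemma \ref{lem:poisson} and the second
  estimate in \eqref{eq:J}. Altogether,
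  \[
    \int_\TT|1_\M S-S^\sharp|\ll P^{n(s-\DD)-1/10}.
  \]
  The integrand is $O(P^{ns})$, so the second assertion follows.
\end{proof}

It remains to show that the change of weight is harmless on $\M$.

\begin{lemma}\label{lem:sieve}
  We have
  \[
    \int_\M|S-S_0|^2\ll P^{n(2s-\DD)-\delta_1}.
  \]
\end{lemma}

\begin{proof}
  Let $w^*$ be an admissible weight that equals $1$ on a neighbourhood of the
  support of $w$, and let $S^*$ be its exponential sum. Then $w^*(x/P)=1$ on the
  support of $W-W_0$. Let $\psi\in L^2(\M)$ have norm $1$. By Cauchy's inequality
  and \eqref{eq:weights},
  \begin{align*}
    \Big|\int_\M\psi\,(S-S_0)\Big|^2
    &\ll P^{ns-\delta_1}\sum_{x\in\OO^s}w^*(x/P)\Big|\int_\M\psi(\alpha)\Phi(\alpha\cdot G(x))\dd\alpha\Big|^2\\
    &=P^{ns-\delta_1}\int_\M\int_\M\psi(\alpha)\overline{\psi(\beta)}S^*(\alpha-\beta)\dd\alpha\dd\beta
    \leq P^{ns-\delta_1}\int_{\M-\M}|S^*| .
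  \end{align*}
  Lemma \ref{lem:major} holds for every admissible weight, so the last integral
  is $O(P^{n(s-\DD)})$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  We decompose
  \[
    S_0-S^\sharp=1_\m S_0+1_\M(S_0-S)+(1_\M S-S^\sharp).
  \]
  By Lemmas \ref{lem:minor}, \ref{lem:sieve} and \ref{lem:major}, there is
  $\delta\in(0,\delta_1)$ with
  $\int_\TT|S_0-S^\sharp|^2\ll P^{n(2s-\DD)-2\delta}$. Put
  $N_0(m):=\sum_{G(x)=m}W_0(x)$. Parseval's identity and
  \eqref{eq:coefficients} give
  \[
    \sum_{m\in\OO^T}\Big|N_0(m)-\Ser(m)\Int(P^{-\vd}m)P^{n(s-\DD)}\Big|^2\ll P^{n(2s-\DD)-2\delta}.
  \]
  This sum has $O(P^{n\DD})$ nonzero terms. By Cauchy's inequality, the sum of
  the absolute values is therefore $O(P^{ns-\delta})$. Finally,
  $\sum_m|N(P;m)-N_0(m)|\ll P^{ns-\delta_1}$ by \eqref{eq:weights}.
\end{proof}

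The remaining proofs use Theorem \ref{thm:main} mainly in the following form.

\begin{lemma}\label{lem:use}
  Fix $\epsilon>0$. All but $O(P^{n\DD-\delta})$ of the $m\in\OO^T$ with
  $\Ser(m)\Int(P^{-\vd}m)\geq\epsilon$ satisfy
  $N(P;m)\geq\frac12\epsilon P^{n(s-\DD)}$.
\end{lemma}

\begin{proof}
  Each exception contributes at least $\frac12\epsilon P^{n(s-\DD)}$ to the sum
  in Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:almostall}]
  By generic smoothness, there is a nonzero polynomial $\Delta$ over $\OO$ that
  vanishes on the critical values of $F$. For $\epsilon>0$, let
  $\mathcal K_\epsilon$ be the compact set of $x\in V^s$ with
  $|x|\leq1/\epsilon$ for which every archimedean absolute value of
  $\Delta(F(x))$ is at least $\epsilon$. Choose an admissible weight that is
  positive on $\mathcal K_\epsilon$.

  By Lemma \ref{lem:positive} and compactness, we have
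  $\Ser(m)\Int(P^{-\vd}m)\gg_\epsilon1$ for all locally represented $m$ such that
  \[
    P^{-\vd}m\in F(\mathcal K_\epsilon)\qquad\text{and}\qquad
    |\Delta(m)|_\ppp\geq\epsilon\quad\text{for all }\ppp\in\mathcal S_0 .
  \]
  By Lemma \ref{lem:use}, all but $o(P^{n\DD})$ of these $m$ lie in $F(\OO^s)$.

  Every locally represented $m$ satisfies $P^{-\vd}m\in F(V^s)$. The sets
  $F(\mathcal K_\epsilon)$ and $F(V^s)$ are semialgebraic, so their intersections
  with the unit box are Jordan measurable. As $\epsilon\to0$, the former exhaust
  the latter up to a null set. The zero set of $\Delta$ in $\OO_\ppp^T$ is also
  null. Hence the locally represented $m$ that violate the displayed conditions
  have an upper density that tends to $0$ with $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
  We may assume that the coefficients are integral. Since all $d_j\geq2$, setting
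  $y=0$ or $x=0$ shows that $F$ and $H$ are non-singular systems. By
  \eqref{eq:nonsing}, Theorem \ref{thm:main} applies to both.

  Suppose that we are given a point of $X$ over each completion of $K$, and a
  finite set of places at which these points are to be approximated. We include
  all archimedean places. We enlarge the set $\mathcal S$ of finite places so
  that it contains the sets $\mathcal S_0$ for $F$ and $H$, and so that it
  consists of all prime ideals above a finite set of rational primes.

  The variety $X$ is smooth and geometrically irreducible. The locus where the
  Jacobian matrices of $F$ and $H$ both have rank $T$ is open, and it is
  non-empty because $F$ and $H$ are dominant. After a small perturbation, the
  given points lie in this locus. We represent them by
  $(x_\infty,y_\infty)\in V^{s+s'}$ and by
  $(x_\ppp,y_\ppp)\in\OO_\ppp^{s+s'}$ for $\ppp\in\mathcal S$.

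  Let $M$ be a high power of the product of the rational primes below
  $\mathcal S$. Choose $(x_0,y_0)\in\OO^{s+s'}$ congruent to $(x_\ppp,y_\ppp)$
  modulo $M\OO_\ppp$ for all $\ppp\in\mathcal S$. Consider the systems
  \[
    F(x_0+Mx)\qquad\text{and}\qquad H(y_0+My).
  \]
  They have the same $\rho$ as $F$ and $H$, and the same local densities outside
  $\mathcal S$. Take admissible weights that are positive at $x_\infty/M$ and
  $y_\infty/M$, respectively, and supported in small neighbourhoods of these
  points.

  Suppose that $m$ is close enough to $F(x_\ppp)=H(y_\ppp)$ for all
  $\ppp\in\mathcal S$, and that $P^{-\vd}m$ is close enough to
  $F(x_\infty)=H(y_\infty)$. Then Lemma \ref{lem:positive} gives
  $\Ser(m)\Int(P^{-\vd}m)\gg1$ for both systems. There are $\gg P^{n\DD}$ such
  $m$. By Lemma \ref{lem:use}, almost all of them have $\gg P^{n(s-\DD)}$
  representations by the first system and $\gg P^{n(s'-\DD)}$ by the second.

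  Pairing the representations gives $\gg P^{n(s+s'-\DD)}$ solutions
  $(x_0+Mx,\,y_0+My)$ of size $O(P)$. For suitable $M$, weights and $P$, the
  corresponding points of $X(K)$ are as close as we wish to the given points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:values}]
  The Jacobian matrix of $F$ has generic rank $T$. Given $\epsilon>0$, there is
  therefore an admissible weight $w$, supported in the unit box, such that $1-w$
  has integral at most $\epsilon$ over that box. Since $\Ser$ and $\Int$ are
  bounded and $\Int$ has compact support, Theorem \ref{thm:main} gives
  $\sum_{m\in\mathcal Z}N(P;m)=o(P^{ns})$. Hence at most
  $(\epsilon+o(1))P^{ns}$ points of $\OO(P)^s$ are mapped into $\mathcal Z$. This
  proves (1).

  For (2), choose for each $\ppp\in\mathcal S_0$ a point $x_\ppp\in\OO_\ppp^s$ at
  which all $G_j$ take unit values. After a small perturbation, the Jacobian
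  matrix of $G$ has rank $T$ there. Fix a nonzero admissible weight supported in
  the unit box. By Lemma \ref{lem:positive}, we have
  $\Ser(m)\Int(P^{-\vd}m)\gg1$ whenever each $m_j$ lies in a certain invertible
  residue class and $P^{-d_j}m_j$ lies in a certain non-empty open subset of $V$.
  By Mitsui's prime number theorem \cite{Mitsui}, there are
  $\gg P^{nd_j}/\log P$ prime elements $m_j$ with these two properties. The
  resulting $\gg P^{n\DD}(\log P)^{-T}$ tuples outnumber the exceptions in Lemma
  \ref{lem:use}, and (2) follows.
\end{proof}

\end{document}
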